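\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\oS}{\overline{\Sigma}}
\numberwithin{equation}{section}

\begin{document}

\title{On symmetries of commuting entire functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using a finiteness theorem for local symmetries, we extend the theorem of Julia, Fatou and Ritt to transcendental entire functions: two such functions that commute have a common iterate if they share a repelling periodic point, and also if one of them has a bounded set of singular values.
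\end{abstract}

\maketitle

\section{Introduction}

Two entire functions $f$ and $g$ \emph{commute}, or are \emph{permutable}, if $f\circ g=g\circ f$. They \emph{have a common iterate} if $f^m=g^n$ for some $m,n\ge 1$.

In this paper we adapt Levin's method of local symmetries \cite{le90}, \cite{le24} to the problem of deciding when commuting transcendental entire functions have a common iterate.

For rational functions the answer is classical. Two commuting rational functions of degree at least two have a common iterate unless they are conjugate to power, Chebyshev or Latt\`es maps. This is the theorem of Julia \cite{ju}, Fatou \cite{fa} and Ritt \cite{ri}. Julia and Fatou worked with the linearizing function at a common repelling periodic point, and their approach was completed by Eremenko \cite{er}. Pakovich \cite{pa} showed that, apart from the same exceptions, the functions commuting with $f$ are obtained from finitely many of them by composing with iterates of $f$.

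The corresponding problem for transcendental entire functions goes back to Baker \cite{ba58} and Iyer \cite{iy}. Baker proved that only countably many entire functions commute with a given one \cite{ba62}, \cite{ba68}. They have been determined for special functions, such as $ae^{bz}+c$ \cite{ba58} and $z+e^z$ \cite{ko}, and by Ng \cite{ng} for a large class defined by conditions on factorization and on critical points. Much of the later work concerns Baker's weaker question \cite{ba84} of whether commuting functions have the same Julia set. The answer is yes if neither function has a simply connected fast escaping wandering domain \cite{bh}, \cite{brs}. We know of no earlier analogue of the Julia--Fatou--Ritt theorem even for functions with finitely many singular values.

Our results are as follows. Theorem \ref{t-main} gives a dichotomy for an arbitrary pair of commuting transcendental entire functions: \emph{either $f$ and $g$ have a common iterate, or every repelling periodic point of $f$ tends to infinity under the iteration of $g$}. Both cases occur. In particular, a single common repelling periodic point forces a common iterate (Corollary \ref{c-common}). In contrast with the rational case, there are no exceptional pairs.

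We then settle the problem for the Eremenko--Lyubich class $\cB$, which consists of the transcendental entire functions with a bounded set of singular values. By Corollary \ref{c-B}, \emph{if $f\in\cB$, then every non-affine entire function $g$ commuting with $f$ has a common iterate with $f$, and all such $g$ come from finitely many functions by composing with iterates of $f$}. Nothing is assumed about $g$. This is a case of Theorem \ref{t-centralizer}, which needs only a finiteness condition on multipliers. We do not classify the pairs in the second case of the dichotomy, and we do not answer Baker's question for them.

The proofs rest on Theorem \ref{t-finite}. Its model is Levin's theorem \cite[Theorem 2.3]{le24}: a normal family of local symmetries of a compact set, without constant limits, is finite if the set is not laminar and attracting fixed points of symmetries are dense in it. The idea behind that theorem is to magnify a symmetry close to the identity, at a hyperbolic fixed point, until it becomes a translation. (See also the account in \cite[Section 3]{jx}.) A theorem about sets does not suffice here. The Julia set can be the whole plane, as it is for $e^z$, and we do not know in advance that $g$ preserves it. In the rational case one can turn to the measure of maximal entropy \cite{er}, \cite{le90}, \cite{lp}, but a transcendental function has infinite entropy.

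We therefore apply the magnification to a different kind of symmetry, namely to local maps $\varphi$ such that $h\circ\varphi=h$ for some composition $h$ of $f$ and $g$. Such a map cannot have an attracting or repelling fixed point, and neither can a limit of such maps. This observation takes the place of the invariant measure. Two other ingredients are borrowed. The plan of proving that the deck transformations of the linearizing function are affine is Eremenko's \cite{er}. Taking commutators with maps close to the identity is a standard device for groups of diffeomorphisms, see \cite{gh}.

\medskip
{\bf Notations.}
\begin{itemize}
\item $f^n$ is the $n$-th iterate of $f$, and $f^0=\id$.
\item $J(f)$ is the Julia set of $f$.
\item $C(f)$ is the set of non-constant entire functions commuting with $f$.
\item $\deg_a h$ is the local degree of $h$ at the point $a$.
\item The singular values of $f$ are its critical values, its finite asymptotic values and their limit points.
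\item A univalent map is an injective holomorphic map defined on a domain (a connected open set) in $\C$.
\item In a composition, a number $\nu\in\C^*$ stands for the map $z\mapsto\nu z$.
\end{itemize}

\section{Local (fibre) symmetries of commutative semigroups}\label{s-symm}

In this section $\cS$ is a commutative semigroup, under composition, of non-constant entire functions.

\begin{definition}\label{d-symm}
For a non-constant entire function $L$, let $\Sigma_L$ be the set of univalent maps $\varphi$ such that
$$h\circ L\circ\varphi=h\circ L\quad\text{for some } h\in\cS .$$
The elements of $\Sigma:=\Sigma_{\id}$ are the \emph{fibre symmetries} of $\cS$. A family of fibre symmetries on a domain $D$ is \emph{non-trivial} if every sequence in it has a subsequence converging locally uniformly in $D$ to a non-constant function.

We denote by $M_L$ the group of all $\nu\in\C^*$ such that
$$\varphi\in\Sigma_L\iff \nu\circ\varphi\circ\nu^{-1}\in\Sigma_L .$$
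\end{definition}

\begin{lemma}\label{l-basic}
\begin{enumerate}
\item $\Sigma_L$ is closed under restriction, inversion and composition (where it is defined). In particular, if the map $z\mapsto\nu z$ belongs to $\Sigma_L$, then $\nu\in M_L$.
\item If $\varphi\in\Sigma_L$ fixes a point $a$, then $\varphi'(a)$ is a root of unity, and $\varphi'(a)=1$ only if $\varphi=\id$.
\item If $G\circ L=L\circ\nu$ with $G\in\cS$ and $\nu\in\C^*$, then $\nu\in M_L$.
\item Let $L$ be univalent on a disk $B$, and let the domain and the range of $\varphi$ lie in $B$. Then $\varphi\in\Sigma_L$ if and only if $L\circ\varphi\circ(L|_B)^{-1}\in\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $h_1$ serves for $\varphi_1$ and $h_2$ serves for $\varphi_2$, then $h_1\circ h_2=h_2\circ h_1$ serves for both maps, hence for their composition. The rest is clear.

(2) In a suitable local coordinate $\zeta$ centered at $a$ we have $h\circ L=\mathrm{const}+\zeta^k$. In this coordinate $\varphi$ is the multiplication by a $k$-th root of unity.

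(3) Let $h\circ L\circ\varphi=h\circ L$. Since $G$ commutes with $h$,
$$h\circ L\circ(\nu\circ\varphi\circ\nu^{-1})=G\circ h\circ L\circ\varphi\circ\nu^{-1}=G\circ h\circ L\circ\nu^{-1}=h\circ L .$$
Also
$$(h\circ G)\circ L\circ(\nu^{-1}\circ\varphi\circ\nu)=h\circ L\circ\varphi\circ\nu=h\circ L\circ\nu=(h\circ G)\circ L .$$

(4) follows from the definition.
\end{proof}

\begin{theorem}\label{t-finite}
Suppose that $\cS$ contains a transcendental function $f$, and let $D$ be a domain meeting $J(f)$. Then every non-trivial family of fibre symmetries of $\cS$ on $D$ is finite.
\end{theorem}

No condition is imposed on the shape of $J(f)$. The statement is false for polynomials: all rotations $z\mapsto e^{2\pi i/2^n}z$ are fibre symmetries of the semigroup generated by $z^2$.

Let $p$ be a repelling fixed point of an entire function $F$, with multiplier $\lambda=F'(p)$, $|\lambda|>1$. By Poincar\'e's theorem (see \cite[Section 8]{mi}) there is a unique entire function $L$, the \emph{linearizer} of $F$ at $p$, such that
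\begin{equation}\label{e-lin}
L(\lambda z)=F(L(z)),\qquad L(0)=p,\qquad L'(0)=1 .
\end{equation}
If $F\in\cS$, then $\lambda\in M_L$ by Lemma \ref{l-basic}(3). Theorem \ref{t-finite} implies that $M_L$ is not much larger than the group $\lambda^{\Z}$ of powers of $\lambda$.

\begin{theorem}\label{t-discrete}
Let $F\in\cS$ be transcendental, and let $L$ be its linearizer at a repelling fixed point with multiplier $\lambda$. Then $M_L$ is a discrete subgroup of $\C^*$. Hence $\lambda^{\Z}$ has finite index in $M_L$, and $M_L$ contains only finitely many numbers of modulus one.
\end{theorem}

Both theorems are proved in Subsections \ref{ss-key}--\ref{ss-finite}.

\section{Commuting entire functions: preliminaries and main results}\label{s-main}

\subsection{Commuting pairs}
We consider relations of the form
\begin{equation}\label{e-rel}
g^n=f^m,\qquad n\ge1,\quad m\ge 0,
\end{equation}
where $f$ is transcendental. If $m=0$, then $g$ is an affine map of finite order. If $m\ge1$, then $g$ is transcendental and $J(g)=J(f)$.

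\medskip
{\bf Examples.}

1. If $f$ is odd, then $g=-f$ commutes with $f$ and $g^2=f^2$. The map $g(z)=-z$ also commutes with $f$ and satisfies (\ref{e-rel}) with $m=0$.

2. The functions $f(z)=z+\sin z$ and $g=f+2\pi$ commute. They satisfy no relation (\ref{e-rel}), because $f^m(0)=0$ and $g^n(0)=2\pi n$.

\subsection{The action on repelling periodic points}
The following fact is classical. We include its short proof.

\begin{lemma}\label{l-action}
Let $L$ be the linearizer of $F$ at a repelling fixed point $p$ with multiplier $\lambda$. Let $h\in C(F)$ and $j=\deg_p h$. Then $q=h(p)$ is a repelling fixed point of $F$ with multiplier $\lambda^j$. If $L_q$ is the linearizer at $q$, then
$$h(L(z))=L_q(cz^j)\quad\text{for some } c\ne0\text{ and all } z\in\C .$$
If $j=1$, then $c=h'(p)$.
\end{lemma}

\begin{proof}
We have $F(q)=h(F(p))=q$. Write $h(p+z)=q+cz^j+\cdots$ with $c\neq 0$. Comparing the terms of order $j$ in $F\circ h=h\circ F$ gives $F'(q)=\lambda^j$. The germ $u=L_q^{-1}\circ h\circ L$ at $0$ satisfies $u(\lambda z)=\lambda^ju(z)$. As $|\lambda|>1$, only its Taylor coefficient of order $j$ can be non-zero, so $u(z)=cz^j$. The identity extends to $\C$ by analytic continuation.
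\end{proof}

\subsection{Main results}
We start with the theorem about arbitrary commuting pairs.

\begin{theorem}\label{t-main}
Let $f$ be a transcendental entire function and $g\in C(f)$. The following conditions are equivalent:
\begin{enumerate}
\item[(I)] $g^n=f^m$ for some $n\ge1$ and $m\ge0$;
\item[(II)] every periodic point of $f$ has a finite orbit under $g$;
\item[(III)] there is a repelling periodic point $p$ of $f$ such that $g^k(p)$ does not tend to $\infty$ as $k\to\infty$.
\end{enumerate}
Whether or not they hold, the sequence $\deg_p g^k$, $k\ge 1$, is bounded for every repelling periodic point $p$ of $f$.
\end{theorem}

\begin{corollary}\label{c-common}
Two commuting transcendental entire functions have a common iterate if and only if they have a common repelling periodic point. If their Julia sets are different, then every repelling periodic point of either function tends to $\infty$ under the other.
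\end{corollary}

This is immediate from Theorem \ref{t-main}, since functions with a common iterate have the same repelling periodic points and the same Julia set.

Next we give a condition on $f$ alone under which (III) holds for all $g$.

\begin{definition}\label{d-mf}
A transcendental entire function $f$ is \emph{multiplier-finite} if some iterate $F$ of $f$ has a repelling fixed point whose multiplier $\lambda$ has the following property: for each $j\ge1$, only finitely many fixed points of $F$ have multiplier $\lambda^j$.
\end{definition}

For instance, let $u$ be any non-constant entire function with $u(0)=0$. Then $z+ze^{u(z)}$ is multiplier-finite, because its only fixed point is $0$, with multiplier $2$.

\begin{theorem}\label{t-centralizer}
Let $f$ be multiplier-finite. Then:
\begin{enumerate}
\item every $g\in C(f)$ satisfies $g^n=f^m$ for some $n\ge1$, $m\ge0$;
\item there are $g_1,\dots,g_N\in C(f)$ such that
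$$C(f)=\{g_i\circ f^k:\ 1\le i\le N,\ k\ge0\}.$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c-B}
Every $f\in\cB$ is multiplier-finite, so both conclusions of Theorem \ref{t-centralizer} hold for it. In particular, every non-affine entire function $g$ commuting with $f$ has a common iterate with $f$, and $J(g)=J(f)$.
\end{corollary}

\begin{remark}
Example 2 shows that Theorem \ref{t-centralizer} needs some hypothesis on $f$. Theorem \ref{t-main} is still informative there. Let $f(z)=z+\sin z$ and let $g$ be any element of $C(f)$. The repelling fixed points of $f$ are the points $2\pi l$, $l\in\Z$. So $g(0)=2\pi l$ for some $l$, by Lemma \ref{l-action}. The function $g-2\pi l$ commutes with $f$ and fixes $0$. Hence one of its iterates equals $f^m$ for some $m\geq 0$.
\end{remark}

\section{Some results in complex analysis}

\subsection{The theorems of Picard, Fatou and Baker}
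For the second part of the next theorem see \cite{ba68} and \cite[Section 3]{be}.

\begin{theorem}\label{t-classical}
Let $f$ be a transcendental entire function.
\begin{enumerate}
\item With at most one exception, $f$ takes every complex value infinitely often.
\item $J(f)$ is a non-empty perfect set, and $J(f^n)=J(f)$ for $n\ge1$. The repelling periodic points of $f$ form a dense subset of $J(f)$.
\end{enumerate}
\end{theorem}

By (1), if $F$ is transcendental and $L$ is non-constant and entire, then $F\circ L$ takes some value infinitely often and so is transcendental. Hence the iterates of a transcendental function are transcendental, and by (\ref{e-lin}) so are their linearizers.

\subsection{Expansion in the class $\cB$}
The class $\cB$ is closed under composition. We use the following estimate of Eremenko and Lyubich \cite[Lemma 1]{el}; see also \cite{be}.

\begin{theorem}\label{t-EL}
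For every $F\in\cB$ there are $c,R>0$ such that
$$|zF'(z)|\ge c\,|F(z)|\log\frac{|F(z)|}{R}\qquad\text{whenever } |F(z)|>R .$$
\end{theorem}

\subsection{Affine symmetries of an entire function}

\begin{lemma}\label{l-affine}
Let $L$ be a non-constant entire function, and let $\Gamma$ be the group of affine maps $A$ with $L\circ A=L$. If $\Gamma$ is infinite, then the periods of $L$ form a group $\omega\Z$ with $\omega\ne0$, and the translations have index at most two in $\Gamma$.
\end{lemma}

\begin{proof}
The periods form a discrete group, of rank at most one by Liouville's theorem. Suppose that it is trivial. Commutators of affine maps are translations, so $\Gamma$ is then abelian and contains no translation other than $\id$. Hence its elements have a common fixed point $a$. Their multipliers at $a$ are roots of unity of order dividing $\deg_aL$, so $\Gamma$ is finite, a contradiction. Thus the group of periods is $\omega\Z$ with $\omega\neq0$. The linear part of each $A\in\Gamma$ maps this group onto itself, so $A'=\pm1$.
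\end{proof}

\section{Proofs of the main results}

\subsection{Theorems \ref{t-finite}--\ref{t-discrete}: the key lemmas}\label{ss-key}
Let $\cS$ and $L$ be as in Definition \ref{d-symm}. Denote by $\oS_L$ the set of univalent maps $\varphi:D\to\C$ such that, on every relatively compact subdomain of $D$, the map $\varphi$ is a uniform limit of elements of $\Sigma_L$. Put $\oS=\oS_{\id}$.

\begin{lemma}\label{l-closure}
\begin{enumerate}
\item $\oS_L$ is closed under restriction, inversion, composition and conjugation by elements of $M_L$. Lemma \ref{l-basic}(4) remains true for $\oS_L$ and $\oS$.
\item Let $\varphi_k\in\oS_L$, and suppose that each compact subset of a domain $D$ lies in the domain of $\varphi_k$ for all large $k$. If $\varphi_k$ converges locally uniformly in $D$ to a univalent map $\varphi$, then $\varphi\in\oS_L$.
\item If $\varphi\in\oS_L$ fixes a point $a$, then $|\varphi'(a)|=1$.
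\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply the corresponding statement for $\Sigma_L$ to the approximating maps. For the inverse, note that if univalent maps $\varphi_k$ converge locally uniformly to a univalent map $\varphi$ on a domain $D'$, then by Rouch\'e's theorem $\varphi_k^{-1}$ is eventually defined on each compact subset of $\varphi(D')$, and converges there uniformly to $\varphi^{-1}$.

(2) is a diagonal argument.

(3) Suppose that $|\varphi'(a)|\ne1$. Take $\varphi_k\in\Sigma_L$ converging uniformly to $\varphi$ near $a$. By Hurwitz's theorem, for large $k$ the map $\varphi_k$ has a fixed point $a_k$, with $a_k\to a$. Then $\varphi_k'(a_k)\to\varphi'(a)$. But $|\varphi_k'(a_k)|=1$ by Lemma \ref{l-basic}(2), a contradiction.
\end{proof}

In the next two lemmas $F\in\cS$ is transcendental, and $L$ is its linearizer at a repelling fixed point with multiplier $\lambda$. Let
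$$H=\{c\in\C:\ \text{the map } z\mapsto z+c \text{ on }\C\text{ belongs to }\oS_L\}.$$
By Lemma \ref{l-closure}, $H$ is a closed subgroup of $\C$, and $\lambda H=H$. Its identity component $H^0$ is a real vector subspace of $\C$, is open in $H$, and satisfies $\lambda H^0=H^0$. If $c\in H$, then $\lambda^{-n}c\in H^0$ for large $n$, so $c\in H^0$. Therefore
\begin{equation}\label{e-H}
H=\{0\},\quad\text{or } H \text{ is a real line and }\lambda\in\R,\quad\text{or } H=\C .
\end{equation}

The first lemma is Levin's magnification argument.

\begin{lemma}\label{l-magnify}
Let $x\in H$. Suppose that maps $\varphi_k\in\oS_L$ converge to $\id$ uniformly on a disk centered at $x$, and that $c_k:=\varphi_k(x)-x\ne0$ for all $k$. Then $H\ne\{0\}$. If moreover $H$ is a line and $c_k/|c_k|\to\theta$, then $\theta\in H$.
\end{lemma}

\begin{proof}
Translation by $x$ belongs to $\oS_L$. Conjugating by it, we may assume that $x=0$. Choose integers $n_k$ with $1\le|\lambda^{n_k}c_k|<|\lambda|$. Then $n_k\to+\infty$, because $c_k\to0$. The maps
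$$\psi_k(z)=\lambda^{n_k}\varphi_k(\lambda^{-n_k}z)$$
belong to $\oS_L$ and are defined on disks exhausting $\C$. By Cauchy's estimates, $\psi_k'(z)=\varphi_k'(\lambda^{-n_k}z)\to1$ locally uniformly in $\C$. Along a subsequence, $\psi_k(0)=\lambda^{n_k}c_k$ converges to some $c\ne0$, and then $\psi_k(z)\to z+c$. By Lemma \ref{l-closure}(2), $c\in H$. If $H$ is a line, then $\lambda$ is real, so $c$ is a non-zero real multiple of $\theta$.
\end{proof}

The second lemma excludes the two cases of (\ref{e-H}) that correspond to laminar sets in \cite{le24}.

\begin{lemma}\label{l-notrans}
$H=\{0\}$.
\end{lemma}

\begin{proof}
Assume that $H\neq\{0\}$.

\smallskip
{\it Step 1. Let $\delta$ be univalent on a disk $B$ centered at a point of $H$, with $L\circ\delta=L$. Then $\delta$ is affine.}

Note that $\delta\in\Sigma_L$. Suppose first that $H=\C$. For each $u\in B$, the map $z\mapsto\delta(z)-\delta(u)+u$ belongs to $\oS_L$ and fixes $u$. By Lemma \ref{l-closure}(3), $|\delta'(u)|=1$. Hence $\delta'$ is constant.

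Now let $H=\R e$ with $|e|=1$, and let $u\in B\cap H$. For small $t>0$ the maps
$$\varphi_t(z)=\delta^{-1}(\delta(z)+te)$$
are defined on a fixed disk centered at $u$. They belong to $\oS_L$ and tend to $\id$ uniformly on this disk as $t\to0$. Moreover,
$$\varphi_t(u)-u=\frac{te}{\delta'(u)}+O(t^2).$$
By Lemma \ref{l-magnify}, $e/\delta'(u)\in H$. Thus $\delta'$ is real on the segment $B\cap H$. Integrating along the segment, we get $\delta(v)-\delta(u)\in H$ for all $u,v\in B\cap H$. So the map
$$z\mapsto \delta^{-1}\bigl(\delta(z)+\delta(v)-\delta(u)\bigr)+u-v ,$$
which is defined near $u$, belongs to $\oS_L$. It fixes $u$ with multiplier $\delta'(u)/\delta'(v)$. By Lemma \ref{l-closure}(3), $|\delta'|$ is constant on the segment. Being real and continuous there, $\delta'$ is constant on the segment, and therefore on $B$.

\smallskip
{\it Step 2. The fibres of $L$.}
Let $W$ be the set of those $w\in L(H)$ which are not critical values of $L$ and for which $L^{-1}(w)$ is infinite. The set $L(H)$ is uncountable, while $L$ is transcendental and has countably many critical values. By Theorem \ref{t-classical}(1), $W$ is uncountable.

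Let $\Gamma$ be the group of affine maps $A$ with $L\circ A=L$. Let $w=L(x)\in W$ with $x\in H$, and let $L(x')=w$. Since $L$ is univalent near $x$ and near $x'$, there is a univalent map $\delta$ on a disk centered at $x$ with $\delta(x)=x'$ and $L\circ\delta=L$. By Step 1 it is affine, so it extends to an element of $\Gamma$. Hence
\begin{equation}\label{e-fibre}
L^{-1}(w)=\Gamma x .
\end{equation}
In particular $\Gamma$ is infinite. By Lemma \ref{l-affine}, the periods of $L$ form a group $\omega\Z$ with $\omega\ne0$, and the set (\ref{e-fibre}) is a union of at most two cosets of $\omega\Z$.

\smallskip
{\it Step 3. The fibres of $F$.}
By (\ref{e-lin}),
$$L(z+\lambda\omega)=F(L(z/\lambda+\omega))=F(L(z/\lambda))=L(z).$$
So $\lambda\omega$ is a period, and $\lambda\in\Z$. Let $w\in W$ and $F(y)=w$. If $y=L(z)$, then $L(\lambda z)=w$, so $\lambda z$ lies in one of at most two cosets of $\omega\Z$ determined by $w$. Then $z$ lies in one of at most $2|\lambda|$ cosets of $\omega\Z$, which leaves at most $2|\lambda|$ possibilities for $y$. Since $L$ omits at most one value, $F^{-1}(w)$ has at most $2|\lambda|+1$ points. This holds for all $w$ in the infinite set $W$, and contradicts Theorem \ref{t-classical}(1).
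\end{proof}

\subsection{Proof of Theorems \ref{t-finite} and \ref{t-discrete}}\label{ss-finite}

{\it Proof of Theorem \ref{t-finite}.}
We first note the following.

\smallskip
($\star$) {\it Let $q$ be a repelling periodic point of $f$. If maps $\psi_k\in\oS$ converge to $\id$ uniformly on a neighborhood of $q$, then $\psi_k(q)=q$ for all large $k$.}

\smallskip
Indeed, let $F$ be an iterate of $f$ fixing $q$, and let $L$ be its linearizer at $q$. Fix a disk $B$ centered at $0$ on which $L$ is univalent. For large $k$ the maps
$$\tilde\psi_k=(L|_B)^{-1}\circ\psi_k\circ L$$
are defined on a fixed smaller disk centered at $0$. They belong to $\oS_L$ and converge to $\id$. If infinitely many of them moved $0$, then Lemma \ref{l-magnify} would give $H\ne\{0\}$, contrary to Lemma \ref{l-notrans}. This proves ($\star$).

Suppose now that some non-trivial family on $D$ is infinite. It contains a sequence of pairwise different maps $\varphi_k$ converging to a non-constant function, which is univalent by Hurwitz's theorem. Choose a repelling periodic point $q\in D$ of $f$. For large $k$ the maps $\psi_k=\varphi_{k+1}^{-1}\circ\varphi_k$ are defined on a fixed disk centered at $q$. They belong to $\Sigma$, converge uniformly to $\id$, and differ from $\id$. By ($\star$) they fix $q$ for large $k$. By Lemma \ref{l-basic}(2), the numbers $\eta_k=\psi_k'(q)$ satisfy
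$$|\eta_k|=1,\qquad \eta_k\ne1,\qquad \eta_k\to1 .$$

Let $F$, $L$, $B$ and $\tilde\psi_k$ be as in the proof of ($\star$), and let $\lambda=F'(q)$. For fixed large $k$,
$$\lambda^n\tilde\psi_k(\lambda^{-n}z)\to\eta_kz\qquad(n\to\infty)$$
locally uniformly in $\C$. So the rotation $z\mapsto\eta_kz$ belongs to $\oS_L$. It preserves $B$, and hence
$$\chi_k=L\circ\eta_k\circ(L|_B)^{-1}\in\oS .$$
The maps $\chi_k$ converge to $\id$ locally uniformly in $L(B)$, and $q$ is their only fixed point. By Theorem \ref{t-classical}(2), $L(B)$ contains a repelling periodic point $q'\ne q$ of $f$. This contradicts ($\star$) applied at $q'$. \qed

\medskip
{\it Proof of Theorem \ref{t-discrete}.}
Suppose that $\nu_k\in M_L$, $\nu_k\ne1$ and $\nu_k\to1$. Since $J(F)$ is uncountable, it contains a point $w$ that is not a critical value of $L$ and has two different preimages $a,a'$ under $L$. Let $\delta$ be the univalent map on a small disk centered at $a$ with $\delta(a)=a'$ and $L\circ\delta=L$. For large $k$ the commutators
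$$\varphi_k(z)=\delta^{-1}\bigl(\nu_k\,\delta(z/\nu_k)\bigr)$$
are defined on a fixed disk centered at $a$. They belong to $\Sigma_L$ and converge uniformly to $\id$.

By Lemma \ref{l-basic}(4), conjugating by $L$ turns the $\varphi_k$ into fibre symmetries on a fixed disk centered at $w\in J(F)$. These converge to $\id$, so they form a non-trivial family. By Theorem \ref{t-finite} this family is finite. Hence $\varphi_k=\id$ for large $k$, that is,
$$\nu_k\,\delta(z/\nu_k)=\delta(z)\qquad\text{for $z$ near $a$.}$$
For fixed $z$, the function $\nu\mapsto\nu\delta(z/\nu)$ is holomorphic near $\nu=1$ and takes the same value at all these $\nu_k$. So its derivative at $\nu=1$ vanishes, which means that $\delta(z)=z\delta'(z)$. Thus $\delta(z)=cz$ for a constant $c$, and $L(cz)=L(z)$ on $\C$. Since $L'(0)\ne0$, we get $c=1$. This contradicts $a'\ne a$.

So $M_L$ is discrete. A discrete subgroup of $\C^*$ is closed, and therefore meets the compact annulus $\{1\le|\nu|\le|\lambda|\}$ in a finite set. Every coset of $\lambda^{\Z}$ meets this annulus, and the remaining statements follow. \qed

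\subsection{Proof of Theorem \ref{t-main}}
Let $\cS$ be the semigroup generated by $f$ and $g$. It is commutative. Let $p$ be a repelling periodic point of $f$, let $F$ be an iterate of $f$ fixing $p$, and let $\lambda$ and $L$ be the multiplier and the linearizer of $F$ at $p$.

We begin with the last assertion. Put $j_k=\deg_pg^k$. By Lemma \ref{l-action}, $g^k\circ L$ is a function of $z^{j_k}$. So the rotation $z\mapsto e^{2\pi i/j_k}z$ belongs to $\Sigma_L$, and $e^{2\pi i/j_k}\in M_L$ by Lemma \ref{l-basic}(1). By Theorem \ref{t-discrete} there are only finitely many such numbers. Hence the sequence $j_k$ is bounded.

(I)$\Rightarrow$(II). If $x$ is periodic for $f$, then the points $g^{nk}(x)=f^{mk}(x)$, $k\ge0$, form a finite set. So the orbit of $x$ under $g$ is finite.

(II)$\Rightarrow$(III) holds because $f$ has repelling periodic points.

(III)$\Rightarrow$(I). Let $p$ be as in (III). By Lemma \ref{l-action}, all points $g^k(p)$ are repelling fixed points of $F$. Infinitely many terms of this sequence lie in a bounded set, and such a set contains only finitely many fixed points of $F$. So two terms coincide. Thus there are a repelling fixed point $q$ of $F$ and an iterate $G=g^l$, $l\ge1$, with $G(q)=q$.

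Let $\lambda_q$ and $L_q$ be the multiplier and the linearizer of $F$ at $q$. Lemma \ref{l-action} gives $\lambda_q^{\,j}=\lambda_q$ for $j=\deg_qG$. Hence $j=1$, and
$$G(L_q(z))=L_q(\mu z),\qquad \mu=G'(q)\ne0 .$$
By Lemma \ref{l-basic}(3), $\mu\in M_{L_q}$. By Theorem \ref{t-discrete}, $\mu^s=\lambda_q^{\,t}$ for some $s\ge1$ and $t\in\Z$.

If $t<0$, then $G^s\circ F^{|t|}\circ L_q=L_q$, so $G^s\circ F^{|t|}=\id$. This is impossible, because $F$ is not injective. Hence $t\ge0$ and $G^s\circ L_q=F^t\circ L_q$. Therefore $G^s=F^t$, which is (I). \qed

\subsection{Proof of Theorem \ref{t-centralizer} and Corollary \ref{c-B}}

{\it Proof of Theorem \ref{t-centralizer}.}
Let $F$ and $\lambda$ be as in Definition \ref{d-mf}, let $p$ be the corresponding fixed point, and let $L$ be the linearizer of $F$ at $p$.

(1) Let $g\in C(f)$. By Lemma \ref{l-action}, $g^k(p)$ is a fixed point of $F$ with multiplier $\lambda^{j_k}$, where $j_k=\deg_pg^k$. By the last assertion of Theorem \ref{t-main}, $j_k$ takes finitely many values. So the points $g^k(p)$ lie in a finite set. Thus (III) holds, and so does (I).

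(2) From now on $\cS=\{f^k:k\ge1\}$. Let $g\in C(f)$, with $g^n=f^m$. Since $(f^m)'(p)\ne0$, the chain rule shows that $c_g:=g'(p)\ne0$. By Lemma \ref{l-action}, the point $q=g(p)$ lies in the finite set $Q$ of fixed points of $F$ with multiplier $\lambda$, and
\begin{equation}\label{e-gL}
g\circ L=L_q\circ c_g .
\end{equation}

We claim that, for every univalent map $\varphi$,
\begin{equation}\label{e-conj}
\varphi\in\Sigma_L\iff c_g\circ\varphi\circ c_g^{-1}\in\Sigma_{L_q}.
\end{equation}
By (\ref{e-gL}) and the commutation of $f$ and $g$, the right-hand side means that
$$g\circ f^k\circ L\circ\varphi=g\circ f^k\circ L\qquad\text{for some } k\ge1 .$$
This clearly follows from $\varphi\in\Sigma_L$. Conversely, applying $g^{n-1}$ to it gives $f^{m+k}\circ L\circ\varphi=f^{m+k}\circ L$, so $\varphi\in\Sigma_L$. This proves (\ref{e-conj}).

Call $g,\tilde g\in C(f)$ equivalent if $g(p)=\tilde g(p)$ and $c_g/c_{\tilde g}\in\lambda^{\Z}$. By (\ref{e-conj}), the equality $g(p)=\tilde g(p)$ implies that $c_g/c_{\tilde g}\in M_L$. Since $Q$ is finite and $\lambda^{\Z}$ has finite index in $M_L$ (Theorem \ref{t-discrete}), there are finitely many equivalence classes.

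Fix $a\ne a'$ with $L(a)=L(a')$. Fix also $r>0$ such that $L_q$ is univalent on $\{|z|<r\}$ for all $q\in Q$. By (\ref{e-gL}), $L_q(c_ga)=L_q(c_ga')$. Hence
$$|c_g|\ge\frac{r}{\max(|a|,|a'|)}\qquad\text{for all } g\in C(f).$$
So each class contains an element $g_i$ for which $|c_{g_i}|$ is least. If $g$ is in the class of $g_i$, then $c_g=\lambda^kc_{g_i}$ with $k\ge0$. By (\ref{e-gL}) and (\ref{e-lin}),
$$g\circ L=g_i\circ L\circ\lambda^k=g_i\circ F^k\circ L .$$
Therefore $g=g_i\circ F^k$, and $F^k$ is an iterate of $f$. Conversely, every function $g_i\circ f^k$ commutes with $f$. \qed

\medskip
{\it Proof of Corollary \ref{c-B}.}
Let $F$ be an iterate of $f$ that has a repelling fixed point. Then $F\in\cB$. By Theorem \ref{t-EL}, every fixed point $z$ of $F$ with $|z|>R$ satisfies
$$|F'(z)|\ge c\log\frac{|z|}{R}.$$
So the fixed points of $F$ with any given multiplier form a bounded, hence finite, set. Thus $f$ is multiplier-finite, and Theorem \ref{t-centralizer} applies. If $g\in C(f)$ is not affine, then $m\ge1$ in the relation $g^n=f^m$. So $f$ and $g$ have a common iterate, and $J(g)=J(f)$. \qed

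\end{document}
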